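\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{fullpage}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\tm}[1]{\langle #1\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{Circle Squaring in Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Laczkovich's solution of Tarski's circle squaring problem, in the Borel form due to Marks and Unger, to every homogeneous space of a Lie group that carries an invariant measure. We show that two bounded Borel sets of the same positive measure, whose boundaries have upper Minkowski dimension smaller than the dimension of the space, are equidecomposable with Borel pieces. This covers left translations in nilpotent and solvable Lie groups, where the result appears to be new even with arbitrary pieces. The proof reduces the question to bounded displacement problems inside orbits of one-parameter subgroups, which we solve by a dyadic counting criterion.
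\end{abstract}
\maketitle

\section{Introduction}

Two subsets $A,B$ of a space $X$ with an action of a group $G$ are \emph{equidecomposable} if there are a finite partition $A=A_1\sqcup\dots\sqcup A_m$ and elements $g_i\in G$ with $B=g_1A_1\sqcup\dots\sqcup g_mA_m$. The notion goes back to the paradox of Banach and Tarski \cite{BT}, and it connects measure theory with amenability, discrepancy theory and descriptive set theory \cite{TW}.

\begin{defi}[Borel equidecomposability]
The sets $A,B$ are \emph{Borel equidecomposable} if the pieces $A_i$ can be chosen to be Borel sets.
\end{defi}

Tarski \cite{Tarski} asked whether a disk and a square of the same area are equidecomposable by isometries. Laczkovich \cite{L90} proved that they are, using only translations. He then showed \cite{L92} that the same holds for any two subsets of $\R^n$ of equal positive measure that satisfy the following condition.

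\begin{defi}[Small boundary]
A subset of an $n$-dimensional manifold is \emph{bounded} if its closure is compact. A bounded set has \emph{small boundary} if its topological boundary has upper Minkowski dimension less than $n$, with respect to one (and then every) Riemannian metric.
\end{defi}

The pieces in Laczkovich's theorem were made measurable by Grabowski, M\'ath\'e and Pikhurko \cite{GMP1} and Borel by Marks and Unger \cite{MU}. Their regularity has since been improved further \cite{MNP,UVW}. Tarski's problem can be asked just as well in any homogeneous geometry.

\begin{question}\label{q:main}
Let a Lie group act transitively on a manifold and preserve a measure. Are two sets with small boundary and the same positive measure always equidecomposable? Can the pieces be Borel if the sets are?
\end{question}

Answers are known in two opposite situations. When the group is abelian, the papers above apply. They rest on discrepancy estimates for translations of a torus and on the geometry of $\Z^d$-orbits; see also \cite{CS}. When the action has a local spectral gap \cite{BIS}, as on spheres and hyperbolic spaces of dimension at least two, Grabowski, M\'ath\'e and Pikhurko \cite{GMP2} obtain Lebesgue measurable pieces with no condition on the boundary. For spheres, Slutsky \cite{Slutsky} has recently solved the related Borel Ruziewicz problem. Neither approach reaches a non-abelian solvable group acting on itself, since such an action has no local spectral gap. We know of no earlier answer even for the Heisenberg group with arbitrary pieces.

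In this paper we give a positive answer to both parts of Question \ref{q:main}. The argument is the same for all groups, and it uses neither Fourier analysis nor a spectral gap.

\subsection{Summary of Results}

Manifolds and Lie groups are assumed to be second countable. A \emph{volume} on a manifold is a measure with a smooth positive density in each chart.

\medskip
\noindent{\bf Homogeneous spaces.} Our main result is the following.

\begin{thm}\label{thm:main}
Let a Lie group $G$ act smoothly and transitively on a manifold $X$ of dimension $n\geq1$, preserving a volume $\mu$. Let $A,B\subset X$ be bounded Borel sets with small boundary and positive measure. Then $A$ and $B$ are Borel equidecomposable if and only if $\mu(A)=\mu(B)$.
\end{thm}

In particular, we may take any Lie group of positive dimension, acting on itself by left translations, with its left Haar measure. In \S\ref{sec:applications} we deduce:

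\begin{cor}\label{cor:nonborel}
If $A,B$ are as in Theorem \ref{thm:main} but not necessarily Borel, and $\mu(A)=\mu(B)$, then they are equidecomposable with pieces that are Lebesgue measurable and have the property of Baire.
\end{cor}

\begin{cor}\label{cor:balls}
In a connected homogeneous Riemannian manifold, every metric ball is Borel equidecomposable by isometries with every compact piecewise smooth domain of the same volume. In a Carnot group, every Carnot--Carath\'eodory ball is Borel equidecomposable by left translations with every coordinate cube of the same volume.
\end{cor}

Thus the circle can be squared with Borel pieces in each of Thurston's eight geometries, including $\mathrm{Nil}$ and $\mathrm{Sol}$.

\begin{remark}
The hypothesis on the boundary cannot be removed from Theorem \ref{thm:main}. Already in the plane there are Jordan domains of equal area that are not equidecomposable \cite{L03}.
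\end{remark}

\noindent{\bf Flows.} Finite dimensionality of $G$ plays no role. By a \emph{flow in $G$} we mean a smooth action $(\varphi^t)_{t\in\R}$ of $\R$ on $X$ by elements of $G$. What we prove is:

\begin{thm}\label{thm:flows}
Let $G$ be a transitive group of diffeomorphisms of an $n$-manifold $X$, $n\geq 1$, preserving a volume $\mu$. Suppose that there are flows $\varphi_1,\dots,\varphi_n$ in $G$ whose generating vector fields are linearly independent at some point $o$. Then any two bounded Borel sets with small boundary and the same positive measure are Borel equidecomposable.
\end{thm}

\noindent{\bf Bounded displacement.} Our starting point is the work of Dymarz, Kelly, Li and Lukyanenko \cite{DKLL} on separated nets in nilpotent Lie groups, which builds on the criteria of Laczkovich \cite{L92spread} and Whyte \cite{Whyte}. They obtain a bounded displacement bijection from counts on dyadic tiles that are smaller than the perimeter by a power \cite[\S\S2.5, 3.3]{DKLL}. They also handle non-commutativity by splitting the group into columns, the cosets of a central one-parameter subgroup \cite[\S\S2.2, 3.4]{DKLL}.

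We combine these two ideas. Each flow $\varphi_j$ divides a neighborhood of $o$ into columns, and suitable times of the flow generate an action of $\Z^d$ on each column. In \S\ref{sec:columns} we prove a dyadic criterion for bounded displacement in these actions. In \S\ref{sec:construction} we write $\one_A-\one_B$, after finitely many cuts, as a sum of $n$ functions, the $j$th of which satisfies the criterion for $\varphi_j$. The group generated by all the flows together may be non-amenable, and we never need to understand its orbits. Integer rounding takes place only inside single columns, where we use a theorem of Marks and Unger.

\begin{question}
Can the pieces in Theorem \ref{thm:main} be chosen Jordan measurable, as they can in $\R^n$ by \cite{MNP}?
\end{question}

\section{Types, coordinates and columns}\label{sec:prelim}

From now until \S\ref{sec:applications} we work under the hypotheses of Theorem \ref{thm:flows}. Sets with small boundary are preserved by $G$ and by finite unions, intersections and differences. Their boundaries are null, so those of positive measure have non-empty interior.

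\subsection{Types}

It is convenient to allow several copies of $X$, as in \cite{TW}. The \emph{formal union} of bounded Borel sets $E_1,\dots,E_m$ is $\bigcup_i E_i\times\{i\}\subset X\times\N$. Two formal unions are equivalent if there is a Borel bijection between them that acts on the first coordinate, at each point, by one of finitely many elements of $G$. The equivalence classes are called \emph{types}. They form a commutative monoid under formal union.

We write $[E]$ for the type of a set $E$, so $[A]=[B]$ means that $A$ and $B$ are Borel equidecomposable. We write $T\leq T'$ if $T+T''=T'$ for some type $T''$. For a bounded Borel function $u:X\to\{0,1,2,\dots\}$ with bounded support, set
$$[u]=\sum_{i\geq1}[\{u\geq i\}].$$
Then $[u+u']=[u]+[u']$. We never use a cancellation law for types.

\subsection{Coordinates}\label{sec:coordinates}

Choose a chart in which $o=0$, the flow $\varphi_1^t$ is translation by $te_1$, and the generator of $\varphi_j$ at $0$ is $e_j$. We use the supremum norm $|\cdot|$ on $\R^n$ and $\Z^d$, and write $Q(x,s)=\{y:|y-x|<s\}$.

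Choose $L>0$ and small disks $Y_j$ about $0$ in the hyperplanes $\{x_j=0\}$ such that $(y,t)\mapsto\varphi_j^t(y)$ is a diffeomorphism from $Y_j\times(-L,L)$ onto an open subset of the chart. For $t\in\R^n$ and $1\le j\le n$ put
$$\Phi^j_t=\varphi_j^{t_j}\circ\dots\circ\varphi_1^{t_1},\qquad \Phi_t=\Phi_t^n .$$
The derivative of $t\mapsto\Phi_t(0)$ at $0$ is the identity. Hence we can fix $0<r\leq\min(1/2,L/8)$ such that $U=Q(0,r)$ has the following properties.
\begin{enumerate}[(a)]
\item For each $j$, the closure of $U$ lies in the image of $Y_j\times(-L/4,L/4)$.
\item For $x\in U$, the map $t\mapsto\Phi_t(x)$ near $t=0$ has a $C$-biLipschitz inverse $\tau(x,\cdot)$ defined on $U$. In particular $|\tau(x,y)|\leq C|x-y|$. The maps $\Phi_{\tau(x,y)}$ are $C$-Lipschitz on $U$.
\item If $\gamma$ is a composition of at most $2n$ maps $\varphi_j^t$ with $|t|\leq w\leq r$, then on $U$ we have $|\gamma x-x|\leq Cw$ and $\|D\gamma-I\|\leq Cw$. Changing each of the times by at most $\eta$ changes $\gamma x$ by at most $C\eta$.
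\end{enumerate}
Here and below, $C$ is a constant that depends only on the chart, the flows and $\mu$. Its value may vary from line to line.

An \emph{$s$-cube} is a set $x+[-s/2,s/2)^n$ with center $x\in s\Z^n$. For a subset $E$ of the chart, let $\vol_s(E)$ be the Lebesgue measure of the union of the $s$-cubes that meet $E$. A $C$-Lipschitz map increases $\vol_s$ by at most a constant factor. A set $E\subset U$ has small boundary if and only if, for some $\epsilon>0$, we have $\vol_s(\partial E)\leq s^\epsilon$ for all small $s$.

\subsection{Columns}\label{sec:latticetimes}

Let $d\geq2$ be an integer, to be chosen later, and let $\beta_i=2^{i/(d+1)}$ for $1\le i\le d$. For $v\in\Z^d$ let $\tm v\in[-L/2,L/2)$ be the representative of $L\,(v\cdot\beta)$ modulo $L$. We call these numbers \emph{lattice times}. The following facts are classical.

\begin{lemma}\label{lem:times}
There is a constant $C_d$, depending only on $d$ and $L$, such that:
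\begin{enumerate}[(i)]
\item as $v$ ranges over a box of side $N$ in $\Z^d$, at most $C_d(1+sN^d)$ of the points $\tm v$ lie in any given arc of length $s$ in $\R/L\Z$;
\item for $0<\eta<1$, every point of $\R/L\Z$ is within $\eta$ of some $\tm v$ with $|v|\leq C_d\,\eta^{-1/d}$.
\end{enumerate}
\begin{proof}
Let $v\neq0$ and let $v_0$ be the integer nearest to $v\cdot\beta$. Then $v\cdot\beta-v_0$ is a non-zero algebraic integer in a field of degree $d+1$, and its other $d$ conjugates are $O(|v|)$. Its norm is at least $1$ in absolute value, so $|\tm v|\geq c\,|v|^{-d}$ with $c=c(d,L)>0$. This gives (i).

By the pigeonhole principle, for each $m\geq0$ there is $v_m$ with $0<|v_m|\leq2^m$ and $|\tm{v_m}|\leq L2^{-md}$. Also $|\tm{v_m}|\geq c2^{-md}$. Starting from any point, subtract integer multiples of $\tm{v_0},\tm{v_1},\dots$ in turn, so that the remainder after step $m$ is at most $L2^{-md}$. The multipliers are bounded in terms of $d$ and $L$, so the vector accumulated by step $m$ has norm $O(2^m)$. This gives (ii).
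\end{proof}
\end{lemma}

Fix $j$, and identify $Y_j\times[-L/2,L/2)$ both with its image in $X$ and with $Y_j\times\R/L\Z$. The sets $\{y\}\times\R/L\Z$ are the \emph{$j$-columns}. The formula
\begin{equation}\label{eq:action}
v\cdot(y,t)=(y,\,t+\tm v \bmod L)
\end{equation}
defines a free Borel action of $\Z^d$ that preserves each column. Each $v$ acts piecewise by at most two elements of the flow $\varphi_j$.

\begin{defi}[Moves]
A \emph{move in direction $j$} consists of a Borel set $E\subset U$ and a vector $v\in\Z^d$ with $|\tm v|<L/4$, such that $E'=\varphi_j^{\tm v}E\subset U$. We write it as $E\to E'$, call $E$ and $E'$ its \emph{ends}, and call $|v|$ its \emph{length}.
\end{defi}

By property (a), such a move agrees with the action \eqref{eq:action} of $v$ on $E$. Its reverse $E'\to E$ is a move of the same length.

\subsection{Reduction to a small cube}

Finitely many cuts suffice to cancel all but a small part of $A$ and $B$. The proof uses the exhaustion argument of Banach and Tarski \cite{BT}.

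\begin{lemma}\label{lem:start}
Let $A,B$ be bounded Borel sets with small boundary and $\mu(A)=\mu(B)>0$. Let $Q_0\subset U$ be an open cube and let $\eta>0$. Then there are a non-empty bounded open set $O$, a type $T$, and disjoint Borel sets $A_0,B_0\subset Q_0$ with small boundary, such that $\mu(A_0)=\mu(B_0)$, the Lebesgue measure of $A_0\cup B_0$ is less than $\eta$, and
$$[A]=[O]+T+[A_0],\qquad [B]=[O]+T+[B_0].$$
\begin{proof}
By transitivity there are a small cube $O$ about $0$ and $g,g'\in G$ with $gO\subset A$ and $g'O\subset B$. Put $E_0=A\setminus gO$ and $F_0=B\setminus g'O$.

Let $\Gamma=\{g_0,g_1,\dots\}\leq G$ be generated by the maps $\varphi_j^t$ with $t$ rational, together with countably many elements whose translates of $U$ cover $X$. For any Borel sets $E,F$ of positive measure there is $h\in\Gamma$ with $\mu(hE\cap F)>0$. To see this, we may assume $E,F\subset U$. Choose density points $x\in E$ and $y\in F$. Then $\mu(\Phi_tE\cap F)>0$ for $t=\tau(x,y)$, and by continuity the same holds for some rational $t$.

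Define
$$E_{m+1}=E_m\setminus g_m^{-1}F_m,\qquad F_{m+1}=F_m\setminus g_mE_m.$$
At each step we remove congruent sets, so $\mu(E_m)=\mu(F_m)$. No $\Gamma$-translate of $\bigcap_m E_m$ meets $\bigcap_m F_m$. Therefore $\mu(E_m)\to0$. All of the sets $E_m,F_m$ have small boundary.

Cover the closure of $A\cup B$ by $p$ translates of $U$. Use them to cut each of $E_m$ and $F_m$ into $p$ parts with small boundary, and move the parts into $U$. Now cut each part along the $s$-cubes. The number of resulting pieces is at most $(Cp\,\mu(E_m)+o(1))s^{-n}$ as $s\to0$. By property (b), each piece can be moved to within distance $Cs$ of any prescribed point of $Q_0$. If $m$ is large and then $s$ is small, we can therefore place all the pieces disjointly in $Q_0$, with total Lebesgue measure less than $\eta$. Let $A_0$ and $B_0$ be the resulting images of $E_m$ and $F_m$.
\end{proof}
\end{lemma}

\section{Bounded Displacement Along Columns}\label{sec:columns}

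In this section we show that infinitely many moves in one direction, of unbounded length, can be replaced by a single equidecomposition, provided their ends are sparse enough.

\subsection{Two theorems on actions of $\Z^d$}

Let $\Z^d$ act freely, in a Borel way, on a standard Borel space $\Omega$. Join $x$ to $v\cdot x$ by an edge whenever $|v|=1$. For $f:\Omega\to\R$, a \emph{transport with divergence $f$} is an antisymmetric real function $\psi$ on the oriented edges such that $\sum_y\psi(x,y)=f(x)$ for every $x$. This is called an $f$-flow in \cite{MU}; we reserve the word flow for the $\varphi_j$. A \emph{box} in $\Omega$ is a set $R\cdot x$, where $R\subset\Z^d$ is a product of intervals.

\begin{thm}[{Marks--Unger \cite[Lemma 5.4]{MU}}]\label{thm:MU}
Let $d\geq2$, let $f:\Omega\to\Z$ be Borel, and let $\psi$ be a Borel transport with divergence $f$. Then there is an integer-valued Borel transport $\psi'$ with divergence $f$ such that $|\psi-\psi'|\leq3^d$.
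\end{thm}

\begin{thm}[{Gao--Jackson \cite[Theorem 3.1]{GJ}; see also \cite{MU}}]\label{thm:GJ}
For each $N\geq1$ there is a Borel equivalence relation on $\Omega$ whose classes are boxes with all side lengths in $\{N,N+1\}$.
\end{thm}

\subsection{The column criterion}

\begin{prop}[Column criterion]\label{prop:column}
Fix a direction $j$, an integer $M\geq1$, and numbers $1\geq w_0\geq w_1\geq\dots>0$. Let $D_0,D_1,\ldots\subset U$ be pairwise disjoint Borel sets with
$$D_k\subset Q(0,2^{-k}),\qquad \diam D_k\leq Mw_k.$$
For each $k$, let $\cM_k$ be a finite family of moves in direction $j$ such that:
\begin{enumerate}[(i)]
\item their ends lie in $D_k\cup D_{k+1}$ and cover no point more than $M$ times;
\item their lengths are at most $Mw_k^{-1/2}$.
\end{enumerate}
For $k_0$ large, put
$$u=\sum_{k\geq k_0}\ \sum_{(E\to E')\in\cM_k}\one_E,\qquad u'=\sum_{k\geq k_0}\ \sum_{(E\to E')\in\cM_k}\one_{E'}.$$
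Then $u,u'\leq2M$, and there is a Borel set $S\subset Q(0,C2^{-k_0})$ with $[u]+[S]=[u']+[S]$.
\end{prop}

\begin{proof}
Each point lies in $D_k\cup D_{k+1}$ for at most two values of $k$, so $u,u'\leq2M$. Let $\Omega$ be the union of the $j$-columns that meet $Q(0,2^{-k_0})$, with the action \eqref{eq:action}. Let $S$ be the set of points $(y,t)\in\Omega$ with $|t|\leq2^{-k_0}$. Then $S\subset Q(0,C2^{-k_0})$. In this proof, constants $C'$ may also depend on $d$ and $M$.

\begin{claim}\label{claim:transport}
There is a bounded Borel transport on $\Omega$ with divergence $u-u'$.
\begin{proof}
We spread each unit of mass over larger and larger dyadic boxes; compare \cite[\S4]{MU}. Let $\nu_m$ be the uniform probability measure on $\{0,\dots,2^m-1\}^d$. If $|z|\leq2^m$, we can carry $\nu_m$ to its translate by $z$ along a fixed path of $|z|$ unit steps. Each step puts at most $2^{-md}$ on any edge. So this transport has size at most $2^{m(1-d)}$, and it is supported within distance $2^{m+1}$ of the origin. The measure $\nu_{m+1}$ is an average of such translates of $\nu_m$, so there is also a transport from $\nu_m$ to $\nu_{m+1}$ with these bounds.

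Let $m_k$ be the least integer with $2^{m_k}\geq Mw_k^{-1/2}$. Consider a move in $\cM_k$ with vector $v$, and a point $x$ in its initial set. Carry the unit mass at $x$ through the copies of $\nu_0,\nu_1,\dots,\nu_{m_k}$ based at $x$. Then translate it by $v$, and reverse the spreading to collect it at $v\cdot x$. This is a transport with divergence $\one_{\{x\}}-\one_{\{v\cdot x\}}$. For each $m\leq m_k$ it has two terms of size at most $2^{m(1-d)}$, supported within distance $2^{m+1}$ of $x$ and of $v\cdot x$ respectively.

We sum these transports over all $k\geq k_0$, all moves and all points $x$. Fix an edge, and let $R_m$ be the box of radius $2^{m+1}$ about one of its endpoints. By (i), the sum of the absolute values of the contributions to this edge is at most
\begin{equation}\label{eq:load}
M\sum_{m\geq0}2^{m(1-d)}\sum_{k:\,m_k\geq m}\#\big(R_m\cap(D_k\cup D_{k+1})\big).
\end{equation}

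A subset of $U$ of diameter $s$ meets each column inside an arc of length $Cs$. So by Lemma \ref{lem:times}(i), it contains at most $C'(1+s2^{md})$ points of $R_m$. The sets $D_k$ with $k\geq dm$ are disjoint and lie in $Q(0,2^{-dm})$. Together they contribute at most $C'$ to the inner sum of \eqref{eq:load}. If $m_k\geq m$, then $w_{k+1}\leq w_k\leq C'2^{-2m}$. Hence each of the at most $dm$ remaining terms is at most $C'2^{m(d-2)}$.

Thus the inner sum is at most $C'(m+1)2^{m(d-2)}$, and \eqref{eq:load} is at most
$$C'\sum_{m\geq0}(m+1)2^{-m}<\infty.$$
The sum of the transports therefore converges absolutely on every edge, with a uniform bound. It is Borel, and its divergence is $u-u'$.
\end{proof}
\end{claim}

By Theorem \ref{thm:MU} there is a bounded integer-valued Borel transport $\psi$ with divergence $u-u'$. We turn it into a bijection by the tiling argument of \cite{MU}.

Take the boxes of Theorem \ref{thm:GJ} as tiles. For distinct tiles $R,R'$, let $\Psi(R,R')$ be the sum of $\psi$ over the edges from $R$ to $R'$. Then
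\begin{equation}\label{eq:balance}
\sum_{R'}\Psi(R,R')=\sum_{x\in R}\big(u(x)-u'(x)\big),\qquad \sum_{R'}|\Psi(R,R')|\leq C'N^{d-1}.
\end{equation}
By Lemma \ref{lem:times}(ii) there is $N_0$ such that every box of side $N_0$ meets $S$. Each tile then contains at least $\lfloor N/N_0\rfloor^d$ points of $S$. Choose $N$ so that this exceeds $C'N^{d-1}$.

Let $P$ and $P'$ be the formal unions representing $[u]+[S]$ and $[u']+[S]$. Whenever $\Psi(R,R')>0$, match that many points of the copy of $S\cap R$ in $P$ with points of the copy of $S\cap R'$ in $P'$. There are enough points to do this without repetition. By \eqref{eq:balance}, over each tile $P$ and $P'$ now have equally many unmatched points, and we match these with each other.

Making all choices according to a Borel linear order, we get a Borel bijection $P\to P'$. It moves each point by some $v$ with $|v|\leq2N+2$, so it uses only finitely many elements of the flow $\varphi_j$.
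\end{proof}

\section{Constructing the Equidecomposition}\label{sec:construction}

We now prove Theorem \ref{thm:flows}. We cut the two sets into tiny cubes and cancel the cubes contained in one set against those contained in the other. What is left occupies much less volume, so we can pack it into a smaller region and repeat.

Two difficulties arise. First, a set with small boundary can meet an individual column in an arbitrary way, so we have no counting estimate along columns. We get one by confining step $k$ to a region $D_k$ of very small diameter, which is sparse along every column regardless of its contents. Second, a cube has to change direction several times to reach its destination, and many cubes might turn at the same place. We prevent this by sending each cube through a random intermediate position, an idea due to Valiant and Brebner \cite{VB}.

\subsection{Routing}

\begin{lemma}\label{lem:routing}
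There is $\rho_*>0$, depending only on the chart and the flows, with the following property. Let $\rho\leq\rho_*$, let $K\geq1$ be an integer, and put $\delta=\rho^K$ and $w=\rho^{1/2}$. Let $|a|\leq r/2$. Let $(x_i)_{i\in I}$ and $(y_i)_{i\in I}$ be families in $\delta\Z^n\cap Q(a,2\rho)$, each taking any value at most twice.

Then there are $t_i,t_i'\in\R^n$ with $|t_i|,|t_i'|\leq Cw$ and $\Phi_{t_i}(x_i)=\Phi_{t_i'}(y_i)$, such that for every $z$ and every $1\le j\le n$,
$$\#\{i:\Phi^j_{t_i}(x_i)\in Q(z,\delta)\}\leq M_0,\qquad \#\{i:\Phi^j_{t_i'}(y_i)\in Q(z,\delta)\}\leq M_0,$$
where $M_0=4nK+4$.
\begin{proof}
Choose the $t_i$ independently and uniformly in $[-w,w]^n$, and set $t_i'=\tau(y_i,\Phi_{t_i}(x_i))$. By property (b), the map $t_i\mapsto t_i'$ is $C$-biLipschitz and $|t_i'|\leq Cw$. So each of $(t_i)$ and $(t_i')$ is a family of independent vectors whose densities are at most $Cw^{-n}$ and are supported in $[-Cw,Cw]^n$. We use nothing else, so it is enough to treat the first family.

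All the points $\Phi^j_{t_i}(x_i)$ lie in $Q(a,Cw)$. Fix $j$ and a point $z\in\delta\Z^n\cap Q(a,Cw)$. Let $\mathcal E_i$ be the event that $\Phi^j_{t_i}(x_i)\in Q(z,2\delta)$. Then
$$\sum_i\mathbb P(\mathcal E_i)\leq Cw^{-n}\int_{|t|\leq Cw}\#\{i:\Phi^j_t(x_i)\in Q(z,2\delta)\}\,dt.$$

Fix all coordinates of $t$ except the first, which we call $\sigma$. The condition in the integral says that $x_i+\sigma e_1$ lies in a certain set of diameter at most $C\delta$, which depends on neither $i$ nor $\sigma$. This is possible only if $x_i$ is within $C\delta$ of one fixed line parallel to $e_1$. There are at most $C\rho/\delta$ such indices $i$. For each of them, $\sigma$ is confined to an interval of length $C\delta$. Hence
$$\sum_i\mathbb P(\mathcal E_i)\leq C\rho/w=C\rho^{1/2}\leq\rho^{1/4}$$
if $\rho_*$ is small.

By independence, the probability that at least $M_0$ of the events $\mathcal E_i$ occur is at most $\rho^{M_0/4}=\rho\,\delta^n$. There are two families, $n$ values of $j$, and at most $\delta^{-n}$ points $z$. So with probability at least $1-2n\rho>0$, this happens for none of them. Every cube of radius $\delta$ lies in some $Q(z,2\delta)$ with $z\in\delta\Z^n$, which gives the lemma.
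\end{proof}
\end{lemma}

\subsection{Cancelling cubes}

Set $\alpha=1/(8n)$. Given $\rho_0$, define
$$\rho_{k+1}=\rho_k^{1+\alpha},\qquad w_k=\rho_k^{1/2},\qquad a_k=2^{-k-1}re_1,\qquad D_k=Q(a_k,C_0w_k).$$
Here $C_0\geq1$ is a constant of the same kind as $C$, specified in the proof of Proposition \ref{prop:step}. We fix $\rho_0\leq\rho_*$ small enough for the finitely many inequalities below that require it. \emph{This choice depends only on the chart, the flows and $\mu$.} In particular we require $C_0w_k\leq2^{-k-4}r$ for all $k$. Then the sets $D_k$ are pairwise disjoint and $D_k\subset U\cap Q(0,2^{-k})$.

The remaining parameters will depend on the sets to be decomposed. They are a number $\epsilon$ and an integer $K$ with
\begin{equation}\label{eq:parameters}
0<\epsilon\leq\frac{\alpha}{1+\alpha},\qquad K\geq\frac{n+2}{\epsilon}.
\end{equation}
We put $\delta_k=\rho_k^K$, and we define the lattice times of \S\ref{sec:latticetimes} using $d=4(K+1)$.

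\begin{defi}
A pair of disjoint Borel sets $(A_k,B_k)$ with $\mu(A_k)=\mu(B_k)$ is a \emph{$k$-pair} if:
\begin{enumerate}[({P}1)]
\item $A_k\cup B_k\subset Q(a_k,\rho_k)$;
\item $\vol_{\delta_k}(A_k\cup B_k)\leq(\rho_{k+1}/8)^n$;
\item $\vol_s(\partial A_k\cup\partial B_k)\leq\rho_k^{-1}s^\epsilon$ for all $0<s\leq\delta_k$.
\end{enumerate}
We write $f_k=\one_{A_k}-\one_{B_k}$.
\end{defi}

\begin{prop}\label{prop:step}
There is $M$, independent of $k$, such that for every $k$-pair $(A_k,B_k)$ there are a $(k+1)$-pair $(A_{k+1},B_{k+1})$, a type $T$, and a finite family $\cM_k$ of moves in the directions $1,\dots,n$, satisfying:
\begin{enumerate}[(i)]
\item $[A_k]=T+[A_{k+1}]$ and $[B_k]=T+[B_{k+1}]$;
\item $f_k-f_{k+1}=\sum_{(E\to E')\in\cM_k}(\one_E-\one_{E'})$;
\item the ends of the moves lie in $D_k\cup D_{k+1}$ and cover no point more than $M$ times;
\item the lengths of the moves are at most $Mw_k^{-1/2}$.
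\end{enumerate}
\end{prop}

\begin{proof}
Write $\rho,w,\delta$ for $\rho_k,w_k,\delta_k$. Let $(Q_i)_{i\in I}$ be the $\delta$-cubes that meet $A_k\cup B_k$, and let $x_i$ be the center of $Q_i$. By (P1), $x_i\in Q(a_k,2\rho)$ and $\delta^n\#I\leq C\rho^n$.

Call $Q_i$ \emph{positive} if it is contained in $A_k$, \emph{negative} if it is contained in $B_k$, and \emph{mixed} otherwise. Match positive cubes with negative cubes until one kind runs out.

\begin{claim}\label{claim:unmatched}
The unmatched cubes have total Lebesgue measure at most $C\rho^{n+1}$.
\begin{proof}
Let $p$, $q$ and $b$ be the numbers of positive, negative and mixed cubes. A mixed cube meets $\partial A_k\cup\partial B_k$. By (P3) and \eqref{eq:parameters},
$$b\,\delta^n\leq\rho^{-1}\delta^\epsilon\leq\rho^{n+1}.$$
The density of $\mu$ varies by a factor of at most $1+C\rho$ on the union of the cubes. Since $\mu(A_k)=\mu(B_k)$, we get $|p-q|\leq C\rho(p+q)+Cb$. The number of unmatched cubes is $|p-q|+b$, and the claim follows.
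\end{proof}
\end{claim}

\noindent\emph{Moving the cubes.} Call the points of $4\delta\Z^n\cap Q(a_k,\rho_{k+1}/2)$ \emph{slots}. Since $\delta\leq\rho_{k+1}/8$, there are at least $(\rho_{k+1}/8\delta)^n$ slots, and by (P2) this is at least $\#I$. Give each cube $Q_i$ a slot $y_i$, in such a way that two cubes share a slot exactly when they are matched.

Apply Lemma \ref{lem:routing} to $(x_i)$ and $(y_i)$. The map $\Phi_{t_i'}^{-1}\circ\Phi_{t_i}$ takes $x_i$ to $y_i$. It is a composition of $2n$ flow maps, in the directions $1,\dots,n,n,\dots,1$. Replace each of its $2n$ times by a lattice time within $\rho\delta$ of it. By Lemma \ref{lem:times}(ii), the corresponding vectors can be chosen with
\begin{equation}\label{eq:length}
|v|\leq C_d(\rho\delta)^{-1/d}=C_d\,\rho^{-1/4}=C_d\,w^{-1/2}.
\end{equation}
Call the resulting composition $\gamma_i\in G$. By property (c), we have $|\gamma_ix_i-y_i|\leq C\rho\delta$, and the derivatives of $\gamma_i$ and $\gamma_i^{-1}$ are within $Cw$ of the identity. Thus for $|h|\leq\delta$,
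\begin{equation}\label{eq:almost}
|\gamma_i(x_i+h)-(y_i+h)|\leq Cw\delta,\qquad |\gamma_i^{-1}(y_i+h)-(x_i+h)|\leq Cw\delta .
\end{equation}
In particular $\gamma_iQ_i\subset Q(y_i,\delta)$, and these cubes are disjoint for different slots.

Set
$$A'=\bigcup_i\gamma_i(A_k\cap Q_i),\qquad B'=\bigcup_i\gamma_i(B_k\cap Q_i).$$
Both unions are disjoint, because a shared slot holds one positive and one negative cube. So $[A']=[A_k]$ and $[B']=[B_k]$.

Finally, choose a lattice time within $\rho\delta$ of $-2^{-k-2}r$, again satisfying \eqref{eq:length}. Let $g$ be the corresponding element of the flow $\varphi_1$. It is a translation in our chart, and it takes $a_k$ to within $\rho\delta$ of $a_{k+1}$. Define
$$A_{k+1}=g(A'\setminus B'),\qquad B_{k+1}=g(B'\setminus A').$$
These sets are disjoint and have equal measure, and (i) holds with $T=[A'\cap B']$.

\begin{claim}
The sets $A_{k+1},B_{k+1}$ form a $(k+1)$-pair.
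\begin{proof}
They lie within $\rho_{k+1}/2+2\delta\leq\rho_{k+1}$ of $a_{k+1}$, which is (P1).

For (P2), consider the part of $A'\triangle B'$ near a slot $y$. If $y$ belongs to an unmatched cube, this part lies in $Q(y,\delta)$. If $y$ is shared, then by \eqref{eq:almost} it lies within $Cw\delta$ of the boundary of $y+[-\delta/2,\delta/2]^n$. By \eqref{eq:parameters} we have $\delta_{k+1}=\rho^{\alpha K}\delta\leq w\delta$. So the contribution of the slot to $\vol_{\delta_{k+1}}$ is at most $C\delta^n$ in the first case and at most $Cw\delta^n$ in the second. Claim \ref{claim:unmatched} now gives
$$\vol_{\delta_{k+1}}(A_{k+1}\cup B_{k+1})\leq C\rho^{n+1}+Cw\rho^n\leq C\rho^{n+1/2}.$$
On the other hand, $\rho_{k+2}^n=\rho^{n(1+\alpha)^2}\geq\rho^{n+1/3}$. So (P2) holds if $\rho_0$ is small.

For (P3), let $s\leq\delta_{k+1}$ and put $Z=\partial A_k\cup\partial B_k$. The boundaries of $A_{k+1}$ and $B_{k+1}$ lie in
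$$\bigcup_i g\gamma_i\big((Z\cap\overline{Q_i})\cup\partial Q_i\big).$$
Each $s$-cube meets at most $3^n$ of the closed cubes $\overline{Q_i}$. Also $\vol_s(\partial Q_i)\leq Cs\delta^{n-1}$ and $\#I\leq\delta^{-n}$. The maps $g\gamma_i$ are $C$-Lipschitz, so
$$\vol_s(\partial A_{k+1}\cup\partial B_{k+1})\leq C\vol_s(Z)+Cs/\delta .$$
Since $\delta=\delta_{k+1}^{1/(1+\alpha)}\geq s^{1/(1+\alpha)}$, we have $s/\delta\leq s^{\alpha/(1+\alpha)}\leq s^\epsilon$. The right-hand side is therefore at most $C\rho^{-1}s^\epsilon$. This is at most $\rho_{k+1}^{-1}s^\epsilon$ once $C\rho_0^\alpha\leq1$.
\end{proof}
\end{claim}

\noindent\emph{The family of moves.} Let $\cM_k$ consist of:
\begin{enumerate}[(1)]
\item for each $i$, the $2n$ successive moves by which $\gamma_i$ carries $A_k\cap Q_i$;
\item for each $i$, the reverses of the $2n$ moves by which $\gamma_i$ carries $B_k\cap Q_i$;
\item the moves $A'\setminus B'\to A_{k+1}$ and $B_{k+1}\to B'\setminus A'$.
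\end{enumerate}
The sums of $\one_E-\one_{E'}$ over these three groups are $\one_{A_k}-\one_{A'}$, $\one_{B'}-\one_{B_k}$ and $\one_{A'}-\one_{B'}-f_{k+1}$. Adding them gives (ii). Statement (iv) follows from \eqref{eq:length}.

By property (c), all ends other than $A_{k+1}$ and $B_{k+1}$ lie within $Cw$ of $a_k$. We take $C_0$ to be this constant, so these ends lie in $D_k$. The sets $A_{k+1},B_{k+1}$ lie in $D_{k+1}$ by (P1). Each end of a move in (1) or (2) with index $i$ lies within $C\delta$ of a corresponding point among
$$x_i,\qquad y_i,\qquad \Phi^j_{t_i}(x_i),\qquad \Phi^j_{t_i'}(y_i)\qquad(1\le j\le n).$$
By Lemma \ref{lem:routing}, these ends cover no point more than $CM_0$ times. The moves in (3) add only four ends. This proves (iii), with $M$ depending on $K$ but not on $k$.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:flows}]
Let $A,B$ be bounded Borel sets with small boundary and the same positive measure. Apply Lemma \ref{lem:start} with $Q_0=Q(a_0,\rho_0)$ and $\eta=(\rho_1/8)^n$. We obtain an open set $O$ and sets $A_0,B_0$.

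Choose $\epsilon$ as in \eqref{eq:parameters} so that $\vol_s(\partial A_0\cup\partial B_0)\leq s^\epsilon$ for all small $s$. As $s\to0$, the quantity $\vol_s(A_0\cup B_0)$ tends to the Lebesgue measure of $A_0\cup B_0$, which is less than $\eta$. Hence $(A_0,B_0)$ is a $0$-pair if $K$ is large enough. Fix such a $K$ satisfying \eqref{eq:parameters}. This determines $d$ and $M$, and we may take $M$ to be an integer with $M\geq2C_0$.

Repeated application of Proposition \ref{prop:step} gives $k$-pairs $(A_k,B_k)$, families $\cM_k$, and types $T_k$ with
\begin{equation}\label{eq:types}
[A]=[O]+T_k+[A_k],\qquad [B]=[O]+T_k+[B_k]\qquad\text{for all }k.
\end{equation}

Let $k_0$ be large. For each $j$, the moves in direction $j$ from the families $\cM_k$ satisfy the hypotheses of Proposition \ref{prop:column}. We get functions $u_j,u_j'\leq2M$ and a set $S_j$, all supported in $Q(0,C2^{-k_0})$, with
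\begin{equation}\label{eq:columns}
[u_j]+[S_j]=[u_j']+[S_j].
\end{equation}

The function $f_k$ is supported in $D_k$, and the $D_k$ are disjoint. So at every point $f_k$ vanishes for all large $k$. Summing Proposition \ref{prop:step}(ii) over $k\geq k_0$ therefore gives the pointwise identity
$$\one_{A_{k_0}}+\sum_ju_j'=\one_{B_{k_0}}+\sum_ju_j .$$
Pass to types and add $\sum_j[S_j]$ to both sides. By \eqref{eq:columns},
\begin{equation}\label{eq:stable}
[A_{k_0}]+W=[B_{k_0}]+W,\qquad\text{where }W=\sum_j\big([u_j]+[S_j]\big).
\end{equation}

It remains to absorb $W$. We have $W\leq n(2M+1)\,[Q(0,C2^{-k_0})]$, and $M$ does not depend on $k_0$. Choose $n(2M+1)$ elements of $G$ that send $o$ to distinct points of $O$. If $k_0$ is large enough, they send $Q(0,C2^{-k_0})$ to disjoint subsets of $O$. Then $[O]=W+W'$ for some type $W'$. Adding $W'+T_{k_0}$ to both sides of \eqref{eq:stable} and using \eqref{eq:types}, we conclude that $[A]=[B]$.
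\end{proof}

\subsection{Application: homogeneous spaces}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A Borel equidecomposition preserves $\mu$, so equality of the measures is necessary. Conversely, fix $o\in X$. The orbit map $g\mapsto go$ is a submersion. So there are $\xi_1,\dots,\xi_n$ in the Lie algebra of $G$ whose vector fields are linearly independent at $o$. Apply Theorem \ref{thm:flows} with $\varphi_j^t=\exp(t\xi_j)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nonborel}]
The interiors and closures of $A$ and $B$ are Borel sets with small boundary, and all four have the same measure. By Theorem \ref{thm:main}, the closure of $A$ is Borel equidecomposable with the interior of $B$. Restricting this equidecomposition gives an injection $A\to B$. In the same way we get an injection $B\to A$.

The usual proof of the Schr\"oder--Bernstein theorem combines the two injections into an equidecomposition. Its pieces lie in the $\sigma$-algebra generated by the Borel sets and the translates of $A$ and $B$. The boundaries of $A$ and $B$ are null and nowhere dense, so every set in this $\sigma$-algebra is Lebesgue measurable and has the property of Baire.
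\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:balls}]
Piecewise smooth domains and cubes have small boundary, so we only need to check that balls do.

In the Riemannian case, the $s$-neighborhood of the boundary of $B(x,R)$ lies in $B(x,R+2s)\setminus B(x,R-2s)$. By the Bishop--Gromov inequality this set has volume $O(s)$.

In a Carnot group of step $m$, the Carnot--Carath\'eodory distance is bounded on compact sets by a multiple of the $(1/m)$th power of the Euclidean distance. The volume of a ball is a constant times a power of its radius. Hence the Euclidean $s$-neighborhood of a sphere has volume $O(s^{1/m})$.

In both cases the boundary has upper Minkowski dimension less than $n$, and Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
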